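# Uniform Stability of Oscillatory Integral Estimates for Smooth Phases in Two Dimensions

Claude

*Autonomous unpublished manuscript*

## 1. Definitions and Background Information.

Let $S(x,y)$ be a smooth function near the origin of $\mathbf R^2$, and let $\phi$ be supported near the origin. For $\lambda>0$ we consider
$$J_{S,\phi}(\lambda)=\int_{\mathbf R^2}e^{i\lambda S(x,y)}\phi(x,y)\,dx\,dy. \tag{1.1}$$
The stability problem asks whether the sharp decay estimate for (1.1) persists, with one constant and one neighborhood, when $S$ is replaced by a small perturbation $S+f$. Karpushkin proved that it does when $S$ and $f$ are real-analytic. We prove it for every smooth $S$ of finite type and every $f$ that is small in $C^N$. For each decay rate we also find the smallest possible $N$ and the smallest possible Hölder exponent for $\phi$.

We write $z=(x,y)$, and $\mathbb D_r$ for the disk $|z|<r$. For $0<\alpha\le1$, $[\phi]_\alpha$ is the Hölder seminorm and $\|\phi\|_\alpha=\|\phi\|_\infty+[\phi]_\alpha$. Phases, perturbations and polynomials are real.

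### Newton polygons and weighted forms.

**Definition 1.1.** $S$ has *finite type* at the origin if the Taylor series $\sum s_{ij}x^iy^j$ of $S-S(0)$ is nonzero. Its *Newton polygon* $\mathcal N(S)$ is then the convex hull of the quadrants $(i,j)+[0,\infty)^2$ with $s_{ij}\ne0$. Its *Newton distance* is $\inf\{t:(t,t)\in\mathcal N(S)\}$.

**Definition 1.2.** The *height* $h(S)$ is the supremum of the Newton distance over all smooth coordinate systems centered at the origin. It is $\infty$ if $S$ is not of finite type. We put $p(S)=1$ if $(h(S),h(S))$ is a vertex of $\mathcal N(S)$ in some such system, and $p(S)=0$ otherwise.

**Definition 1.3.** The *type* of $S$ at the origin is the pair $(h(S),p(S))$. Types are ordered lexicographically, and the type at another point is defined by translation.

The height is $1$ at noncritical points and at nondegenerate critical points. At a degenerate critical point of finite type it exceeds $1$, and
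$$J_{S,\phi}(\lambda)=O\big(\lambda^{-1/h(S)}(\ln\lambda)^{p(S)}\big)$$
for smooth $\phi$ of small support ([V], [G2], [IM1], [IM2]). In the language of [G3], the oscillation index is $1/h(S)$ and its multiplicity is $p(S)$.

**Definition 1.4.** Let $k\ge1$. The *$k$-weight* of $x^iy^j$ is $i+kj$. We write $\deg_k$ and $\operatorname{ord}_k$ for the largest and smallest weights occurring in a polynomial or Taylor series. The terms of smallest weight make up the *$k$-initial form*. A *$k$-form* is a nonzero polynomial $Q$ whose terms all have the same weight $D>0$. For such a $Q$ we put
$$d(Q)=\frac{D}{1+k},\qquad n(Q)=\text{the largest order of vanishing of }Q\text{ on }\mathbf R^2\setminus\{0\}.$$

If $Q$ is the $k$-initial form of $S-S(0)$, then the line $i+kj=D$ supports $\mathcal N(S)$. Hence
$$d(Q)\le h(S). \tag{1.2}$$

## 2. Theorems and some history.

The model result is the following.

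**Theorem.** ([K]) *Let $S$ be real-analytic with a degenerate critical point of type $(h,p)$ at the origin. Suppose $f$ is real-analytic and its holomorphic extension is sufficiently small on a fixed complex neighborhood of the origin. Then for smooth $\phi$ supported in a fixed small disk, $|J_{S+f,\phi}(\lambda)|\le C_\phi\lambda^{-1/h}(\ln\lambda)^p$ for $\lambda\ge2$, uniformly in $f$.*

Phong, Stein and Sturm [PSSt] gave another approach to the analytic case, without the sharp logarithm. Varchenko [V] showed that the analogous statement fails in three dimensions.

For smooth functions, the results known to us restrict either the phase or the perturbation. Duistermaat [D] treated $h<2$. Colin de Verdière [CdV] treated $h=2$ when the principal part has an isolated critical point. More recently, Ikromov and Safarov [IS] treated $D_\infty$ singularities, and Ruzhansky, Safarov and Khasanov [RSK] treated certain quartic principal parts with $C^8$ perturbations. For a general smooth phase, linear perturbations were handled by Ikromov, Kempe and Müller [IKeM], and with the sharp logarithm by Ikromov and Müller [IM2].

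The closest result for general phases and nonlinear perturbations is Theorem 2.2 of Greenblatt [G3]. It allows only perturbations in "good directions", whose Newton polygons lie above certain supporting lines of $\mathcal N(S)$. When the line $i=j$ meets $\mathcal N(S)$ inside an unbounded edge, it also requires analyticity, and the smooth statement is left open there. Our first theorem removes both restrictions.

Given a real number $h>1$, put
$$m=\lfloor h\rfloor+1,\qquad \sigma=\frac{mh}{m-h},\qquad N=\lfloor\sigma\rfloor. \tag{2.1}$$
For example, $N=h(h+1)$ when $h$ is an integer.

**Theorem 2.1.** *Let $h>1$ and $p\in\{0,1\}$, and let $S$ be smooth and of type at most $(h,p)$ at the origin. For each sufficiently small $r>0$ there are $\eta,C>0$ such that*
$$|J_{S+f,\phi}(\lambda)|\le C\,\|\phi\|_{1/h}\,\lambda^{-1/h}(\ln\lambda)^p \tag{2.2}$$
*for all $\lambda\ge2$, all $\phi$ supported in $\mathbb D_r$, and all $f\in C^N(\overline{\mathbb D}_r)$ with $\|f\|_{C^N}<\eta$.*

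Taking $(h,p)=(h(S),p(S))$ gives Karpushkin's estimate at every degenerate critical point of a smooth phase of finite type. The classical nondegenerate case is treated in the appendix. Our second theorem says that the hypotheses are optimal.

**Theorem 2.2.** *Let $h>1$ and $p\in\{0,1\}$.*

**a)** *If $S$ is smooth and (2.2) holds for $f=0$ and one smooth $\phi\ge0$ with $\phi(0)>0$, then $S$ has type at most $(h,p)$.*

**b)** *The phase $S=y^m+x^N$ has type at most $(h,0)$, and (2.2) fails for some smooth $f$ of arbitrarily small $C^{N-1}$ norm.*

**c)** *There is no $S$ for which $\|\phi\|_{1/h}$ can be replaced in (2.2) by $\|\phi\|_\alpha$ with $\alpha<1/h$.*

We record three consequences.

**Corollary 2.3.** *In the setting of Theorem 2.1, uniformly in $f$, $c\in\mathbf R$ and $0<\epsilon<\frac12$,*
$$|\{z\in\mathbb D_{r/2}:|S(z)+f(z)-c|<\epsilon\}|\le C\epsilon^{1/h}|\ln\epsilon|^p.$$

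**Corollary 2.4.** *Whether a smooth function has type at most $(h,p)$ depends only on its Taylor polynomial of degree $N$. The polynomials with this property form an open set. Theorem 2.1 holds for every $S\in C^N$ whose Taylor polynomial lies in this set.*

**Corollary 2.5.** *Let $\Phi$ be a smooth map into $\mathbf R^n$, defined near a compact set $K\subset\mathbf R^2$. Suppose that $\theta\cdot\Phi$ has type at most $(h,p)$ at each point of $K$, for each unit vector $\theta$. Then*
$$\Big|\int e^{i\xi\cdot\Psi(z)}\phi(z)\,dz\Big|\le C\|\phi\|_{1/h}|\xi|^{-1/h}(\ln|\xi|)^p$$
*for $|\xi|\ge2$, all $\phi$ supported in $K$, and all $\Psi$ sufficiently $C^N$-close to $\Phi$ on a fixed neighborhood of $K$.*

**Remark 1.** Corollary 2.5 extends the Fourier decay estimate of [IM2] from surfaces in $\mathbf R^3$ to two-dimensional surfaces of any codimension.

**Remark 2.** It is observed in [G1] that the radius in its smooth sublevel set estimates cannot be uniform. There only the derivatives of $f$ at the origin are assumed small, so this does not conflict with Corollary 2.3.

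**Remark 3.** The number $N$ is optimal for the class of all phases of type at most $(h,p)$. A particular phase may tolerate rougher perturbations. We do not determine the best $N$ for each individual phase.

The analytic scheme of the proof goes back to [D] and [K]; see also [RSK] and [IM2]. One normalizes the lower order terms of the perturbation, rescales them to a fixed size, and applies van der Corput's lemma on the surrounding annuli. This reduces matters to the singularities of lower order deformations of a $k$-form, which must be shown to be simpler than the original one. We do this in section 4, using a rational approximation argument and the quantity $D-kh$. No result of [K] is used.

## 3. Preliminary lemmas.

Fix $h$ and $p$, and put
$$\delta=1/h,\qquad \omega(\lambda)=\lambda^{-\delta}(\ln(2+\lambda))^p.$$
Note that $\frac1m+\frac1\sigma=\delta$ and $N\ge m(m-1)\ge m\ge2$. Constants never depend on $\lambda$, $f$ or $\phi$.

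We use the standard sublevel set estimate (see [C]). If $l\ge1$ and $|g^{(l)}|\ge A>0$ on an interval $I$, then
$$|\{y\in I:|g(y)|\le t\}|\le C_l(t/A)^{1/l}. \tag{3.1}$$
Applied to $g'$, it bounds $\int_I|g'|^{-\alpha}$ in terms of $A,|I|,l,\alpha$ whenever $\alpha(l-1)<1$.

**Lemma 3.1.** *Let $I$ be a compact interval and $0<\alpha\le1$. Suppose $g\in C^{\max(l,2)}(I)$ and $|g^{(l)}|\ge A>0$. If $l\ge2$, or if $l=1$ and $g'$ is monotone, then*
$$\Big|\int_Ie^{i\lambda g}\phi\Big|\le C_l\Big((\lambda A)^{-1/l}\|\phi\|_\infty+\lambda^{-\alpha}[\phi]_\alpha\int_I|g'|^{-\alpha}\Big). \tag{3.2}$$
*If $l=1$, then without monotonicity*
$$\Big|\int_Ie^{i\lambda g}\phi\Big|\le C\Big(\frac1\lambda\Big(\frac1A+\frac1{A^2}\int_I|g''|\Big)\|\phi\|_\infty+(\lambda A)^{-\alpha}|I|\,[\phi]_\alpha\Big). \tag{3.3}$$

**Proof.** Let $l=1$. We may assume $g'>0$. Let $Y$ be the inverse of $g$, continued as a constant on each side of $g(I)$, and let $w=Y'$. The integral equals $\int e^{i\lambda u}\phi(Y(u))w(u)\,du$. A shift of $u$ by $s=\pm\pi/\lambda$ reverses the sign of the exponential, so
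$$2\Big|\int_Ie^{i\lambda g}\phi\Big|\le |s|\,\|\phi\|_\infty\operatorname{Var}_{\mathbf R}(w)+[\phi]_\alpha\int|Y(u+s)-Y(u)|^\alpha w(u)\,du.$$
Since $0\le w\le1/A$, this gives (3.3). If $g'$ is monotone, then $\operatorname{Var}_{\mathbf R}(w)\le2/A$. We can then choose the sign of $s$ so that $|Y(u+s)-Y(u)|\le|s|w(u)$ on $g(I)$, which gives (3.2).

Now let $l\ge2$ and $t=\lambda^{-1}(\lambda A)^{1/l}$. By (3.1), the set where $|g'|<t$ has measure $O((\lambda A)^{-1/l})$. By Rolle's theorem, its complement consists of boundedly many intervals on which $g'$ is monotone. Apply the case $l=1$ on each of them. ∎

**Lemma 3.2.** *Let $G$ be smooth on a neighborhood $V$ of a compact set $K$. Let $1\le l\le h$ be an integer and $0<\alpha\le1/l$. Suppose that at each point of $K$ some derivative of $G$ of order between $1$ and $l$ is nonzero. Then there are $\eta,C>0$ such that*
$$|J_{F,\phi}(\lambda)|\le C\lambda^{-\alpha}\|\phi\|_\alpha$$
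*whenever $\lambda>0$, $\operatorname{supp}\phi\subset K$ and $\|F-G\|_{C^N(V)}<\eta$.*

**Proof.** We may assume $\lambda\ge1$. After a partition of unity and rotations, $\phi$ is supported in a square on which $|\partial_y^iF|\ge c>0$ for some $1\le i\le l$. Apply Lemma 3.1 in $y$, noting that $\alpha\le1/i$ and $\alpha(i-1)<1$, and integrate in $x$. ∎

**Definition 3.3.** A smooth function $G$ is *stable* at $z_0$ if there are a neighborhood $U$ of $z_0$ and $\eta,C>0$ such that
$$|J_{F,\phi}(\lambda)|\le C\omega(\lambda)\|\phi\|_\delta \tag{3.4}$$
whenever $\lambda>0$, $\operatorname{supp}\phi\subset U$, and $F=G+f$ with $\|f\|_{C^N(\mathbf R^2)}<\eta$.

Stability is preserved by smooth local coordinate changes, by adding constants, and by multiplying by nonzero constants. By Lemma 3.2, $G$ is stable at $z_0$ if $G-G(z_0)$ vanishes there to order at most $h$.

When $k$ and $D$ are given, we write
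$$\Delta_t(x,y)=(tx,t^ky),\qquad G_t=t^{-D}\,G\circ\Delta_t.$$

**Lemma 3.4. a)** *If $G(0)=0$ and the $k$-initial form $Q$ of $G$ is stable at the origin, then so is $G$.*

**b)** *Let $V$ be a bounded neighborhood of a compact set $K$. Let $\mathcal K$ be a family of smooth functions that is compact in $C^N(\overline V)$, each member being stable at every point of $K$. Then there are $\eta,C>0$ such that (3.4) holds whenever $\operatorname{supp}\phi\subset K$ and $\|F-G\|_{C^N(V)}<\eta$ for some $G\in\mathcal K$.*

**Proof.** a) Let $D$ be the weight of $Q$. By Taylor's theorem, $G_t\to Q$ in $C^N$ on compact sets as $t\to0$. Multiplying $G_t-Q$ by a fixed cutoff, we see that $G_t$ is stable for some small $t$. Hence so is $G$.

b) For a single $G$, multiply $F-G$ by a cutoff equal to $1$ near $K$ and apply a partition of unity to $\phi$. This gives constants $\eta_G,C_G$. Now cover $\mathcal K$ by finitely many of the balls with center $G$ and radius $\eta_G/2$. ∎

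The next two lemmas are a version of Varchenko's algorithm ([V], [IM1]), which we stop as soon as the multiplicities are at most $h$. If $x^ay^M$ is the monomial of highest $y$-degree in a $k$-form $Q$, we put
$$\nu(Q)=D-kh=a+k(M-h). \tag{3.5}$$
Thus $d(Q)\le h$ if and only if $\nu(Q)\le h$, and equality in one means equality in the other.

**Lemma 3.5.** *Let $Q$ be a $k$-form with $y$-degree $M>h$ and $d(Q)\le h$. If $Q$ vanishes to order $n\ge h$ at a real point other than the origin, then $(y-cx^k)^n$ divides $Q$, where $c$ is real and either $c=0$ or $k$ is an integer.*

**Proof.** Let $(x_0,y_0)$ be the point. By (3.5) we have $a<h$. The order of $Q$ at $(0,y)$ is $a$ for $y\ne0$, so $x_0\ne0$. If $y_0=0$, then $y^n$ divides $Q$.

Otherwise $Q$ is not a monomial, so $k=b/q$ in lowest terms. Then $Q$ is a monomial times a product of factors $y^q-c_ix^b$ with complex $c_i\ne0$. The factor with $c_i=y_0^q/x_0^b$ occurs $n$ times. Hence $qkh\le D\le(1+k)h$. If $q\ge2$, then $k>1$ and $qk>1+k$, which is impossible. So $q=1$. ∎

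**Lemma 3.6.** *Let $G$ be smooth and of finite type with $G(0)=0$, and suppose its $1$-initial form has $y$-degree greater than $h$. Then there are $k\ge1$ and a polynomial $\psi$, with $\psi(0)=0$ and $\deg\psi<k$, such that the $k$-initial form $Q$ of $G(x,y+\psi(x))$ has $y$-degree greater than $h$ and*
$$d(Q)>h\quad\text{or}\quad n(Q)\le h. \tag{3.6}$$
*If $\psi\ne0$ and $cx^l$ is its lowest term, then the $l$-initial form of $G$ is divisible by $(y-cx^l)^n$ for some $n>h$.*

**Proof.** Start with $k=1$ and $\psi=0$. Suppose the current initial form has $y$-degree greater than $h$ but fails (3.6). By Lemma 3.5 it has a factor $(y-cx^k)^n$ with $n>h$. Take $n$ maximal and add $cx^k$ to $\psi$. The monomial of lowest $y$-degree in the new initial form is then $x^iy^n$ for some $i$.

Now increase $k$. At first the initial form is this monomial alone. Stop at the first $k$ for which another monomial joins it. If this never happens, take any larger $k$ exceeding $h/(m-h)$. In both cases the new initial form has $y$-degree $n>h$, and we repeat the step.

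The $y$-degrees never exceed the initial one, $M_0$. So the values of $k$, except possibly the last, increase within $\frac1{M_0!}\mathbf Z$. Once $k>h/(m-h)$, (3.5) gives $d(Q)>h$, so the process ends. The last assertion describes the first step at which $c\ne0$. ∎

## 4. Singularities of lower order deformations.

We first bound how fast a polynomial can vanish along a curve, in terms of its part of highest weight.

**Lemma 4.1.** *Let $1\le k<k'$. Let $P$ be a nonconstant polynomial of $y$-degree $L$, let $D=\deg_kP$, and let $Q$ be the sum of its terms of $k$-weight $D$. Let $\psi(x)$ be a polynomial and $D'=\operatorname{ord}_{k'}P(x,y+\psi(x))$. Then*
$$D'-D\le(k'-k)\max\big(n(Q),L/2\big). \tag{4.1}$$

**Proof.** Put $\kappa=k'-k$. For a nonzero polynomial $R$, write
$$\tilde R(x,y)=R(x,y+\psi(x)),\qquad e(R)=\deg_kR-\operatorname{ord}_{k'}\tilde R.$$
The function $e$ is additive on products and nonnegative on polynomials in $x$ alone. If $R=A(x)y-B(x)$ with $A\ne0$, then
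$$\theta(R):=e(R)+\kappa\ge\deg A-\operatorname{ord}A\ge0,$$
where $\operatorname{ord}$ is the order of vanishing at $x=0$.

Fix $\theta\in(\kappa/2,\kappa)$. We first find such an $R$ with $\theta(R)\le\theta$. For $u\in[0,1]$, consider pairs of polynomials satisfying
$$\deg A\le u+\theta,\quad \deg B\le u+\theta+k,\quad \operatorname{ord}A\ge u,\quad \operatorname{ord}(B-A\psi)\ge u+k'.$$
This is a homogeneous linear system. The number of unknowns minus the number of equations is
$$(\lfloor u+\theta\rfloor+1)+(\lfloor u+\theta+k\rfloor+1)-\lceil u\rceil-\lceil u+k'\rceil.$$
Its integral over $[0,1]$ is $2\theta-\kappa>0$, so for some $u$ there is a nonzero solution. Here $A\ne0$, since otherwise $u+k'\le\deg B\le u+\theta+k$, contrary to $\theta<\kappa$. Thus $R=Ay-B$ satisfies $\theta(R)\le\theta$. Dividing by $\gcd(A,B)$ does not increase $\theta(R)$, so we may take $R$ irreducible.

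Write $P=R^sP_1$, where $s\ge0$ and $R$ does not divide $P_1$. The part of $R$ of highest $k$-weight is nonconstant and has $y$-degree at most $1$. It therefore has a real zero other than the origin. Its $s$th power divides $Q$, so $s\le n(Q)$.

By Gauss's lemma, the polynomial
$$Z(x)=A^{L-s}P_1(x,B/A)=A^{L-s}\tilde P_1\big(x,(B-A\psi)/A\big)$$
is nonzero. Expanding the two expressions in monomials gives
$$\deg Z\le\deg_kP_1+(L-s)(\deg_kR-k),$$
$$\operatorname{ord}Z\ge\operatorname{ord}_{k'}\tilde P_1+(L-s)(\operatorname{ord}_{k'}\tilde R-k').$$
Since $\operatorname{ord}Z\le\deg Z$, we obtain $e(P_1)\ge-(L-s)\theta(R)$. Hence
$$D'-D=-s\,e(R)-e(P_1)\le s\kappa+(L-2s)\theta(R).$$
If $2s\ge L$, the right side is at most $n(Q)\kappa$. Otherwise it is at most $L\kappa/2+L(\theta-\kappa/2)$. Letting $\theta\downarrow\kappa/2$ proves (4.1). ∎

**Definition 4.2.** A $k$-form $Q$ is *admissible* if its $y$-degree $M$ exceeds $h$, $d(Q)\le h$, $n(Q)\le h$, and, when $p=0$, $d(Q)$ and $n(Q)$ are not both equal to $h$.

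For an admissible form, (3.5) gives
$$a<h,\qquad a+M\le2h,\qquad k\le\frac{h-a}{M-h},\qquad D\le\frac{h(M-a)}{M-h}\le\sigma. \tag{4.2}$$
Since $n(Q)\le h<M$, the form is not a monomial. Any two of its monomials determine $k$ and $D$, and their exponents are at most $\sigma$. Hence **the pair $(\nu(Q),k)$ takes only finitely many values** on admissible forms.

Let $\Gamma$ be the group of area-preserving maps
$$T_\tau(x,y)=\Big(x+\tau_*,\ y+\sum_{0\le i<k}\tau_ix^i\Big).$$
It contains all translations. A *deformation* of $Q$ is a polynomial $P=Q+(\text{terms of weight less than }D)$. Composition with an element of $\Gamma$ takes deformations to deformations. We call $P$ *trivial* if $P=Q\circ T+c$ for some $T\in\Gamma$ and $c\in\mathbf R$.

**Proposition 4.3.** *Let $P$ be a nontrivial deformation of an admissible $k$-form $Q$, and suppose $P-P(z_0)$ vanishes at $z_0\in\mathbf R^2$ to order greater than $h$. Then in suitable smooth coordinates centered at $z_0$, $P-P(z_0)$ has an admissible $k'$-initial form $Q'$ such that either $\nu(Q')<\nu(Q)$, or $\nu(Q')=\nu(Q)$ and $k'>k$.*

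**Proof.** We may assume $z_0=0$ and $P(0)=0$. Let $H$ be the $1$-initial form of $P$, let $\mu>h$ be its degree, and let $L$ be the $y$-degree of $P$. Every monomial of $Q$ occurs in $P$, so
$$\mu\le a+M\le2h,\qquad L\le D/k\le(1+1/k)h\le2h. \tag{4.3}$$

Write $\nu=\nu(Q)$, and let $D'$ and $\nu'$ refer to $Q'$. We will find an initial form $Q'$ of $y$-degree greater than $h$ that satisfies (3.6) and
$$\nu'<\nu,\qquad\text{or}\qquad\nu'=\nu,\ \ k'>k,\ \ n(Q)=h. \tag{4.4}$$
This suffices. Indeed, $\nu'\le\nu\le h$ gives $d(Q')\le h$, and then $n(Q')\le h$ by (3.6). If $d(Q')=h$, then $\nu'=\nu=h$, so $d(Q)=n(Q)=h$ and $p=1$. Thus $Q'$ is admissible.

*Case 1: $n(H)\le h$.* After a linear change of coordinates, $H$ has $y$-degree $\mu$. Take $k'=1$ and $Q'=H$, so that $\nu'=\mu-h$. If $k>1$, then $\nu'\le a+M-h<\nu$. If $k=1$, then $\mu<D$ because $P\ne Q$, and again $\nu'<\nu$.

*Case 2: $H$ has a real linear factor of multiplicity greater than $h$, and either this factor is $x$ or $k=1$.* When $k=1$, we make a linear change so that the factor is $x$. This preserves $D$, $\nu$, $n(Q)$ and (4.3). It may change $a$ and $M$, but we use $M>h$ below only when $k>1$.

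Apply Lemma 3.6 to $P$ with the roles of $x$ and $y$ exchanged. We claim that $\psi=0$. Otherwise some initial form of $P$ has a factor $(x-cy^l)^n$ with $c\ne0$ and $n>h$. If $l=1$, then $H$ has two distinct linear factors of multiplicity greater than $h$, so $\mu>2h$. If $l\ge2$, then $L\ge ln>2h$. Both contradict (4.3).

So $Q'$ is the initial form of $P$ when $y$ has weight $1$ and $x$ has weight $k'$. We have $k'>1$ because $H$ fails (3.6). Since $x^ay^M$ occurs in $P$, we have $D'\le k'a+M$, that is,
$$\nu'\le(a+M-h)-(k'-1)(h-a).$$
Also $a\le n(Q)\le h$. If $k>1$, then $\nu'\le a+M-h<\nu$. If $k=1$, then $\nu'\le\nu$, with equality only if $a=n(Q)=h$. So (4.4) holds.

*Case 3: $k>1$ and $H$ has a real factor $(y-cx)^n$ with $n>h$.* Apply Lemma 3.6 to $P$ to obtain $\psi$, $k'$ and $Q'$.

Suppose $k'\le k$. Then $\deg\psi<k$, so $P(x,y+\psi(x))$ is again a nontrivial deformation of $Q$. If $k'<k$, it contains $x^ay^M$, so $\nu'\le a+k'(M-h)<\nu$. If $k'=k$, it contains a term of weight less than $D$, so again $\nu'<\nu$.

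Suppose $k'>k$. Lemma 4.1 gives
$$\nu'-\nu\le(k'-k)\big(\max(n(Q),L/2)-h\big).$$
Since $k>1$, (4.3) gives $L<2h$. So the right side is at most $0$, and it vanishes only if $n(Q)=h$. This proves (4.4). ∎

## 5. Proof of Theorem 2.1.

The theorem follows quickly from the next statement.

**Proposition 5.1.** *Every admissible form is stable at the origin.*

**Proof.** We use induction on the finitely many pairs $(\nu(Q),-k)$, ordered lexicographically. Let $Q$ be admissible, and assume the result for all smaller pairs. By Proposition 4.3 and Lemmas 3.2 and 3.4a,
$$\text{every nontrivial deformation of }Q\text{ is stable at every point of }\mathbf R^2. \tag{5.1}$$
The estimate (3.4) is trivial for $\lambda\le1$, so let $\lambda\ge1$. In Steps 1–4 we assume $D\le N$. Step 5 treats $D>N$.

*Step 1. Normalizing the lower order terms.* Let $E$ be the span of the monomials with weight in $(0,D)$. Let $\pi(F)\in E$ be the corresponding part of the Taylor expansion of $F$ at the origin. It involves only derivatives of order at most $N-1$.

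The partial derivatives of $\tau\mapsto\pi(Q\circ T_\tau)$ at $\tau=0$ are $\partial_xQ$ and $x^i\partial_yQ$ for $0\le i<k$. These are linearly independent. To see this, suppose $c\,\partial_xQ+q(x)\partial_yQ=0$. If $c=0$, then $q=0$. If $c\ne0$, then $Q(x,y)=Q(0,y-\psi(x))$, where $\psi'=q/c$ and $\psi(0)=0$. So $Q$ is a multiple of $(y-\psi(x))^M$, contrary to $n(Q)\le h<M$.

Let $E_0$ be the span of these derivatives. Choose a complement $W$ of $E_0$ in $E$ that is spanned by monomials, and let $\Pi:E\to E_0$ be the projection along $W$. Put
$$\Phi_F(\tau)=\Pi\,\pi(F\circ T_\tau).$$
Then $\Phi_Q(0)=0$, and $\Phi_Q$ is a local diffeomorphism at $0$. This has two consequences.

First, **$Q+w$ is nontrivial for every nonzero $w\in W$.** For suppose $Q+w=Q\circ T_\tau+c$. Then
$$Q+w_t=Q\circ T_{\tau(t)}+ct^{-D},\qquad T_{\tau(t)}=\Delta_t^{-1}T_\tau\Delta_t,$$
and $\tau(t)\to0$ as $t\to\infty$. Since $w_t\in W$, we have $\Phi_Q(\tau(t))=0$. Hence $\tau(t)=0$ for large $t$, so $\tau=0$ and $w=0$.

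Second, if $\|f\|_{C^N}<\eta$, then $\Phi_{Q+f}-\Phi_Q$ is $O(\eta)$ in $C^1$ on $|\tau|\le1$. For small $\eta$, the inverse function theorem gives a zero $\tau=O(\eta)$ of $\Phi_{Q+f}$.

We compose the phase and the amplitude with this $T_\tau$ and subtract a constant from the phase. Put $R=2^{k+1}$. The new phase is
$$F=Q+w+g,\qquad w\in W,\qquad |w|+\|g\|_{C^N(\mathbb D_{2R})}\le C\eta,$$
where $|w|$ is the Euclidean norm of the coefficients, and all Taylor coefficients of $g$ of weight less than $D$ vanish. If the original amplitude is supported in $\mathbb D_{1/2}$, the new one is supported in $\mathbb D_1$ and has comparable norm. We call it $\phi$ and assume $\|\phi\|_\delta\le1$.

*Step 2. Rescaling.* We claim that
$$\|g_t\|_{C^N(\mathbb D_{2R})}\le C\eta\qquad(0<t\le1). \tag{5.2}$$
For $i+j\le N$ we have $\partial_x^i\partial_y^jg_t=t^{i+kj-D}(\partial_x^i\partial_y^jg)\circ\Delta_t$. If $i+kj\ge D$, this is $O(\eta)$. Otherwise, expand $\partial_x^i\partial_y^jg$ at the origin with remainder $O(\eta|z|^{N-i-j})$. Each nonzero term has weight at least $D-i-kj$, and also $N-i-j\ge D-i-kj$. So $\partial_x^i\partial_y^jg$ is $O(\eta t^{D-i-kj})$ on $\Delta_t\mathbb D_{2R}$, which proves (5.2).

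Fix $\chi\in C_c^\infty(\mathbb D_2)$ equal to $1$ on $\mathbb D_1$, and put $\beta=\chi-\chi\circ\Delta_2$. Let $l=\max(1,n(Q))$, so that $l\le h$. At each $z\ne0$, some derivative of $Q$ of order between $1$ and $l$ is nonzero; where $Q(z)\ne0$ this follows from Euler's identity. So Lemma 3.2 applies to $Q$ on $\operatorname{supp}\beta$, with $V=\mathbb D_3$, for both $\alpha=1/l$ and $\alpha=\delta$. Let $\eta_0$ be the smaller of the two resulting thresholds.

Fix $\epsilon>0$ so that $\|w'\|_{C^N(\mathbb D_3)}<\eta_0/2$ whenever $w'\in W$ and $|w'|\le\epsilon$. The family
$$\mathcal K=\{Q+w':w'\in W,\ |w'|=\epsilon\}$$
is compact and consists of nontrivial deformations. By (5.1), Lemma 3.4b applies to it with $K=\overline{\mathbb D}_R$ and $V=\mathbb D_{2R}$. Let $\eta_1$ be the resulting threshold. Finally, take $\eta$ so small that $|w|<\epsilon$ and the right side of (5.2) is less than $\min(\eta_0/2,\eta_1)$.

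If $w\ne0$, then $|w_t|$ decreases strictly from $\infty$ to $0$ as $t$ increases. Define $\rho\in(0,1)$ by $|w_\rho|=\epsilon$. If $w=0$, put $\rho=0$. Let $t_*=\max(\rho,\lambda^{-1/D})$, and choose $j_0\ge0$ with $t_*\le2^{-j_0}<2t_*$. Then
$$\phi=\sum_{0\le j<j_0}(\beta\circ\Delta_{2^j})\phi+(\chi\circ\Delta_{2^{j_0}})\phi. \tag{5.3}$$
We also put $\gamma=1+k-D\delta=(1+k)(1-d(Q)/h)\ge0$.

*Step 3. The annuli.* Let $t=2^{-j}$ with $j<j_0$. The $j$th term of (5.3) contributes
$$t^{1+k}\int e^{i\lambda t^D(Q+w_t+g_t)}\,\beta\cdot(\phi\circ\Delta_t)\,dz.$$
Since $t\ge\rho$, we have $\|w_t+g_t\|_{C^N(\mathbb D_3)}<\eta_0$. The amplitude is $\phi(0)\beta$ plus a function whose $\|\cdot\|_\delta$ norm is $O(t^\delta)$. Apply Lemma 3.2 to the first part with $\alpha=1/l$, and to the second with $\alpha=\delta$. The contribution is at most
$$Ct^{1+k}\big((\lambda t^D)^{-1/l}+t^\delta(\lambda t^D)^{-\delta}\big)=C\lambda^{-\delta}t^\gamma\big((\lambda t^D)^{\delta-1/l}+t^\delta\big).$$
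Here $t\le1$ and $\lambda t^D\ge1$. If $\gamma>0$ or $l<h$, the sum over $j$ is therefore $O(\lambda^{-\delta})$. Otherwise $d(Q)=n(Q)=h$, so $p=1$, and the sum is $O(j_0\lambda^{-\delta})=O(\omega(\lambda))$.

*Step 4. The central piece.* If $t_*=\lambda^{-1/D}$, the last term of (5.3) is supported in a set of area $O(\lambda^{-1/d(Q)})=O(\lambda^{-\delta})$, which suffices.

Otherwise $t_*=\rho$, and we change variables by $\Delta_\rho$. The phase becomes $\rho^D(Q+w_\rho+g_\rho)$, where $Q+w_\rho\in\mathcal K$ and $\|g_\rho\|_{C^N(\mathbb D_{2R})}<\eta_1$. The amplitude is supported in $\mathbb D_R$ and has bounded $\|\cdot\|_\delta$ norm. By Lemma 3.4b, the contribution is at most
$$C\rho^{1+k}\omega(\lambda\rho^D)\le C\rho^\gamma\omega(\lambda)\le C\omega(\lambda).$$
This proves that $Q$ is stable when $D\le N$.

*Step 5. The case $D>N$.* By (4.2), $N<D\le\sigma<N+1$. So neither $D$ nor $\sigma$ is an integer, and hence $h$ is not an integer.

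We claim that $(a,M)=(0,m)$. If $a\ge1$, then (4.2) gives
$$D\le\frac{h(m-1)}{m-h}=\sigma-\frac h{m-h}<\sigma-1.$$
If $a=0$ and $M>m$, then $h\ge M/2\ge3/2$, and
$$D\le\frac{h(m+1)}{m+1-h}=\sigma-\frac{h^2}{(m-h)(m+1-h)}\le\sigma-\frac{h^2}2<\sigma-1.$$
Both contradict $D>N$, which proves the claim.

Thus $D=km$, and $k$ is not an integer. After multiplying by a constant,
$$Q=y^m+\sum_{j=1}^{m-2}c_jx^{k(m-j)}y^j.$$
Fix $j$ with $c_j\ne0$, and put $b=k(m-j)$, an integer. Since $k>N/m\ge m-1$, we have $b\le D-k<N-m+2$. So $b\le N-m+1$.

Let $F=Q+f$ with $\|f\|_{C^N}<\eta$, and let $\phi$ be supported in $[-1,1]^2$ with $\|\phi\|_\delta\le1$. We have $\partial_y^{m-1}F=m!\,y+\partial_y^{m-1}f$. For small $\eta$, its zero set is a graph $y=\psi(x)$ with $\|\psi\|_{C^{N-m+1}}=O(\eta)$. Put
$$u(x)=\partial_y^jF(x,\psi(x)),\qquad\rho(x)=|u(x)|^{1/(m-j)}.$$
Then $u-j!\,c_jx^b$ is $O(\eta)$ in $C^b([-1,1])$, so $|u^{(b)}|$ is bounded below. By (3.1) and $D\le\sigma$, for all $s>0$,
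$$|\{x\in[-1,1]:\lambda\rho(x)^m\le s\}|\le C\min\big(1,(s/\lambda)^{1/D}\big)\le C(s/\lambda)^{1/\sigma}. \tag{5.4}$$

Now fix $x$ and write $\rho=\rho(x)$. Since $|\partial_y^mF|$ is bounded below and $\delta(m-1)<1$, the integral $\int_{-1}^1|\partial_yF|^{-\delta}dy$ is bounded. So Lemma 3.1 with $l=m$ bounds the $y$-integral of $e^{i\lambda F}\phi$ by $C(\lambda^{-1/m}+\lambda^{-\delta})$.

We can do better when $\lambda\rho^m\ge1$. For a small fixed $c>0$, at every $y\in[-1,1]$ there is an $i$ with $1\le i\le m-1$ and
$$|\partial_y^iF(x,y)|\ge c\rho^{m-i}. \tag{5.5}$$
For if all of these fail, the case $i=m-1$ gives $|y-\psi(x)|\le Cc\rho$. Taylor expansion of $\partial_y^jF$ about $y$ then gives $|u(x)|\le C'c\rho^{m-j}$, which is false for small $c$.

By Rolle's theorem, $[-1,1]$ splits into boundedly many intervals on each of which $\partial_yF$ is monotone and (5.5) holds for a single $i$. We apply Lemma 3.1 on each, and note that
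$$(\lambda\rho^{m-i})^{-1/i}=\rho(\lambda\rho^m)^{-1/i}\le\rho(\lambda\rho^m)^{-1/(m-1)}.$$
Combining the two bounds, for every $x$ we have
$$\Big|\int e^{i\lambda F}\phi\,dy\Big|\le C\lambda^{-1/m}(1+\lambda\rho(x)^m)^{-\zeta}+C\lambda^{-\delta},\qquad\zeta=\frac1{m-1}-\frac1m.$$
Since $h>m-1$, we have $\zeta>1/\sigma$. By (5.4), the $x$-integral of the first term is at most
$$C\lambda^{-1/m}\sum_{i\ge0}2^{-i\zeta}(2^i/\lambda)^{1/\sigma}\le C\lambda^{-\delta}.$$
So $Q$ is stable in this case too, and the induction is complete. ∎

**Proof of Theorem 2.1.** Functions in $C^N(\overline{\mathbb D}_r)$ extend to $\mathbf R^2$ with comparable norm. It therefore suffices to show that $S$ is stable at the origin. We may assume $S(0)=0$ and, by Lemma 3.2, that $S$ vanishes to order greater than $h$.

After a linear change of coordinates, Lemma 3.6 applies. It gives coordinates in which $S$ has an initial form $Q$ of $y$-degree greater than $h$ satisfying (3.6). By (1.2), $d(Q)\le h$, and hence $n(Q)\le h$.

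Suppose $d(Q)=n(Q)=h$. By Lemma 3.5, after one more shear $y^h$ is the exact power of $y$ dividing $Q$. The monomial of lowest $y$-degree in $Q$ is then $x^{D-kh}y^h=x^hy^h$. So $(h,h)$ is a vertex of the Newton polygon, $S$ has type $(h,1)$, and $p=1$.

Thus $Q$ is admissible in all cases. By Proposition 5.1 and Lemma 3.4a, $S$ is stable. ∎

## 6. Proofs of Theorem 2.2 and the corollaries.

**Proof of Corollary 2.3.** Take a Schwartz function $\Theta\ge0$ with $\Theta\ge1$ on $[-1,1]$ and $\hat\Theta$ compactly supported. Suppose $\phi\ge0$ and $|J_{F,\phi}(\lambda)|\le C\omega(\lambda)$ for $\lambda>0$. Fourier inversion and $\delta<1$ give
$$\int_{|F-c|<\epsilon}\phi\le\int\Theta\Big(\frac{F-c}\epsilon\Big)\phi\le C\int_0^C\omega(s/\epsilon)\,ds\le C\epsilon^\delta|\ln\epsilon|^p. \tag{6.1}$$
Apply this with $F=S+f$ and $\phi=1$ on $\mathbb D_{r/2}$. ∎

**Proof of Theorem 2.2.** a) Assume $S(0)=0$. By (6.1), the set where $|S|<\epsilon$ has area $O(\epsilon^\delta|\ln\epsilon|^p)$ near the origin. This remains true in any smooth coordinates.

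Suppose $h(S)>h$. In suitable coordinates there are then $k>0$ and $D>(1+k)h$ such that every Taylor monomial of $S$ has $i+kj\ge D$. So $|S|\le Ct^D$ on the rectangle $|x|<t$, $|y|<t^k$. Its area $4t^{1+k}$ is not $O(t^{D\delta}|\ln t|)$ as $t\to0$, a contradiction. Hence $h(S)\le h$.

Now suppose $(h,h)$ is a vertex of $\mathcal N(S)$ in some coordinates. Then $i+kj\ge(1+k)h$ on $\mathcal N(S)$ for all $k$ in some interval $[k_1,k_2]$ with $0<k_1<k_2$. Taylor's theorem gives $|S|\le C(xy)^h$ on the region $x^{k_2}<y<x^{k_1}$, for small $x>0$. The part of this region where $xy<s$ has area at least $cs|\ln s|$. This forces $p=1$.

b) The polynomial $y^m+x^N$ is a $k$-form with $k=N/m\ge1$. It has $n\le1$, and $d=mN/(m+N)\le h$ because $N\le\sigma$. So it is admissible for $p=0$. By Proposition 5.1 and part a), its type is at most $(h,0)$.

With $\chi$ as in section 5, put $f=-x^N\chi(z/s)$. Then $\|f\|_{C^{N-1}}=O(s)$, while $S+f=y^m$ near the origin. The height of $y^m$ is at least $m>h$, so (2.2) fails by part a).

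c) Take $\phi=e^{-i\lambda S}\phi_0$, where $\phi_0\ge0$ is a fixed nonzero cutoff. Then $J_{S,\phi}(\lambda)=\int\phi_0$, while $\|\phi\|_\alpha=O(\lambda^\alpha)$. ∎

**Proof of Corollary 2.4.** Let $S$ be smooth and of type at most $(h,p)$. Let $G\in C^N$ have a Taylor polynomial of degree $N$ close to that of $S$. Write $G-S=P+g$, where $P$ is a small polynomial of degree at most $N$ and the derivatives of $g$ through order $N$ vanish at the origin.

The function $\chi(z/s)g$ tends to $0$ in $C^N$ as $s\to0$. So near the origin, $G$ agrees with $S+f$ for some $f$ with $\|f\|_{C^N}<\eta/2$. The conclusion of Theorem 2.1 therefore holds for $G$ on a smaller disk. If $G$ is smooth, Theorem 2.2a shows that its type is at most $(h,p)$. All three assertions follow. ∎

**Proof of Corollary 2.5.** By Theorem 2.1, Lemma 3.4b applies to the compact family $\{\theta\cdot\Phi:|\theta|=1\}$. Take $\lambda=|\xi|$ and $F=(\xi/|\xi|)\cdot\Psi$. ∎

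## Appendix. Nondegenerate critical points.

Suppose $S$ has a nondegenerate critical point at the origin. We check the classical bound
$$|J_{S+f,\phi}(\lambda)|\le C\|\phi\|_1\lambda^{-1}$$
for $f$ small in $C^3$ and Lipschitz $\phi$ supported in a small disk $\mathbb D_r$.

The phase $F=S+f$ has a critical point near the origin. After a translation we may assume that this point is $0$, that $F(0)=0$, that $\phi$ is supported in $\mathbb D_{2r}$, and that $|\nabla F(z)|\ge c|z|$ on $\mathbb D_{4r}$. For $t\le2r$, the functions $t^{-2}F(tz)$ are bounded in $C^3(\mathbb D_2)$, and their gradients are bounded below on $\operatorname{supp}\beta$.

Decompose $\phi$ as in (5.3), with $k=1$ and scales $t=2r\cdot2^{-j}\ge\lambda^{-1/2}$. The central piece has area $O(\lambda^{-1})$. On each annulus, split the amplitude as in Step 3. Integrate by parts twice in the term $\phi(0)\beta$ and once in the remainder. The annulus contributes at most
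$$C\|\phi\|_1\,t^2\big((\lambda t^2)^{-2}+t(\lambda t^2)^{-1}\big),$$
and these terms sum to $O(\|\phi\|_1\lambda^{-1})$.
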